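\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}
\setenumerate{label={\normalfont(\roman*)},itemsep=0pt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\D}{\mathrm D}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\cof}{cof}
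\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}

\title{\textbf{Discontinuous stationary points of\\ conformally invariant polyconvex energies}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every dimension $n\ge2$ we construct a coercive, conformally invariant, strongly polyconvex integrand on a flat torus which has a discontinuous stationary point of finite energy. The map is smooth and conformal away from one point, and it sends every neighbourhood of that point onto a dense set. Thus Hildebrandt's conjecture, proved by Rivi\`ere for quadratic integrands, does not extend to polyconvex ones. The same construction shows that the Michael--Simon inequality fails for uniformly convex anisotropic area functionals in high codimension.
\end{abstract}

\section{Introduction}

We study critical points of variational integrals
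\[
\mathbb E[u]\equiv\int_B F(u,\D u)\dd x,
\]
where $B$ is the unit ball of $\R^n$, $n\geq2$, and $u$ takes values in $\R^m$ or in a flat torus $\R^m/\Gamma$. The integrand $F(y,A)$ is of class $C^1$ and comparable to $|A|^n$. Variations in the target and in the domain lead, respectively, to the systems
\begin{align}
\ddiv F_A(u,\D u)&=F_y(u,\D u),\label{eq:outer}\\
\ddiv T(u,\D u)&=0,\qquad T(y,A)\equiv F(y,A)\,\Id-A^TF_A(y,A).\label{eq:inner}
\end{align}
A map $u\in W^{1,n}$ is a \emph{weak extremal} if it solves \eqref{eq:outer} in the sense of distributions, and a \emph{stationary point} if it also solves \eqref{eq:inner}.

The right-hand side of \eqref{eq:outer} is merely integrable, and systems with this growth can have discontinuous solutions \cite{Frehse}. Hildebrandt \cite{Hildebrandt} conjectured that, for $n=2$, this cannot happen if $\mathbb E$ is \emph{conformally invariant}. We ask whether this principle holds under polyconvexity, the usual ellipticity condition for vectorial problems.

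\subsection{Known results for conformally invariant integrands}

\begin{enumerate}
\item \emph{Quadratic integrands.} If $n=2$ and $F$ is $C^2$ in $A$, conformal invariance forces $F$ to be quadratic \cite{Gruter84}. For harmonic maps and $H$-surfaces, regularity was first proved when the singularities are isolated \cite{SacksUhlenbeck}, when the map is conformal \cite{Gruter81}, or when it is stationary \cite{Schoen}. H\'elein \cite{Helein} treated all weakly harmonic maps, and Rivi\`ere \cite{Riviere} proved the conjecture for the whole class.
\item \emph{Polyconvex integrands.} Without conformal invariance, weak extremals can be Lipschitz and nowhere $C^1$ \cite{MullerSverak,Szekelyhidi}, and minimizers in two dimensions can be singular \cite{GT2}. Guided by Hildebrandt's conjecture, Guerra and Tione \cite{GT} considered conformally invariant and frame indifferent polyconvex integrands $F=F(A)$ with $n=m=2$. They proved that stationary points are smooth off a discrete set, that they satisfy a compactness theorem, and that they are $C^1$ if they preserve orientation.
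\item \emph{Higher dimensions.} For $n\ge3$ we refer to the survey \cite{SS} and to \cite{MS23}. The $n$-dimensional version of Rivi\`ere's system with antisymmetric potential has discontinuous solutions \cite{MS26,Schlagenhauf}. Those examples concern a class of systems which is much larger than that of Euler--Lagrange equations.
\end{enumerate}
We know of no earlier example, in any dimension, of a discontinuous weak extremal of a coercive, conformally invariant, polyconvex energy.

\subsection{Failure of continuity for stationary points}

For $A\in\R^{m\times n}$ with columns $A_i$, let $\wedge A\equiv A_1\wedge\dots\wedge A_n\in\Lambda^n\R^m$. We consider integrands
\begin{equation}\label{eq:rep}
F(y,A)=f(y,|A|^n,\wedge A),\qquad f(y,ts,\pm t\xi)=t f(y,s,\xi)\quad\text{for } t\geq0.
\end{equation}
Their energies are invariant under all conformal changes of variables. We require that, on the set $\{s\ge0,\ (s,\xi)\neq0\}$ and for some $\nu>0$,
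\begin{equation}\label{eq:ell}
\begin{gathered}
f\text{ is smooth},\qquad f\ge\nu s,\qquad \p_sf\geq\nu,\\
\D^2_{(s,\xi)}f\geq0,\text{ and its kernel is the radial direction.}
\end{gathered}
\end{equation}
Then $F\geq\nu|A|^n$, and $F-\nu|A|^n$ is polyconvex. For $n=m=2$, the integrands of this type which do not depend on $y$ belong to the class studied in \cite{GT}.

\begin{theorem}\label{thm:main}
Let $n\geq2$. There are a flat torus $\R^m/\Gamma$, an integrand $F$ on it satisfying \eqref{eq:rep}--\eqref{eq:ell}, and a stationary point $u\in W^{1,n}(B,\R^m/\Gamma)$ of $\mathbb E$ such that:
\begin{enumerate}
\item $u$ is a smooth conformal immersion of $B\setminus\{0\}$, and
\[
|\D u(x)|\approx\frac1{|x|\log(e/|x|)};
\]
\item for every $r\in(0,1)$, the set $u(B_r\setminus\{0\})$ is dense in $\R^m/\Gamma$.
\end{enumerate}
In particular, $u$ has no continuous representative.
\end{theorem}

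The lift of $u$ is an unbounded stationary point with values in $\R^m$, for an integrand which is periodic in $y$. The energy of $u(r\,\cdot)$ tends to $0$ with $r$, so there is no $\e$-regularity theorem either. Since $u$ is stationary, conformal and singular at a single point, even the three results which preceded H\'elein's theorem fail in the polyconvex class.

\begin{remark}[Optimality]
Minimizers of $\mathbb E$ are H\"older continuous \cite{Morrey}. If $F$ does not depend on $y$, so are all weak extremals, by hole filling and the identity $\langle F_A,A\rangle=nF$. For $n=2$ our integrand is $C^{1,1}$ in $A$ and smooth away from $A=0$. By \cite{Gruter84,Riviere}, it cannot be taken $C^2$ at $A=0$.
\end{remark}

\begin{remark}[Limitations]
The dimension $m$ comes from a compactness argument, and we have no explicit bound for it. The construction relies on the minors, and it says nothing about integrands which are convex in $A$, such as $|A|^n$.
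\end{remark}

Our integrand is not frame indifferent, since it depends on the direction of $\wedge A$. If frame indifference is restored, Rivi\`ere's theory gives continuity for every closed Riemannian target.

\begin{proposition}\label{prop:frame}
Let $n=2$, let $\mathcal N\subset\R^m$ be a smooth closed submanifold, and let $F(A)=f(|A|^2,|\wedge A|)$. Assume that $f(s,d)$ is positively $1$-homogeneous, even in $d$, convex and smooth away from $0$, with $\p_sf\geq\nu>0$ on $\{s\ge 2|d|,\ s>0\}$. Then every stationary point of $\mathbb E$ in $W^{1,2}(B,\mathcal N)$ belongs to $W^{1,q}_{\rm loc}$ for all $q<\infty$.
\end{proposition}

\subsection{Application to anisotropic minimal surfaces}

We call a norm \emph{uniformly convex} if it is smooth away from $0$ and its Hessian degenerates only in the radial direction. An \emph{elliptic integrand} is a smooth family $G(y,\cdot)$ of uniformly convex norms on $\Lambda^n\R^m$. An $n$-dimensional immersion is \emph{$G$-stationary} if it is a critical point of the associated parametric integral.

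For the area, the Michael--Simon inequality \cite{MichaelSimon} states that on a stationary submanifold $\Sigma\subset\R^m$
\begin{equation}\label{eq:MS}
\|\varphi\|_{L^{n/(n-1)}(\Sigma)}\le C\|\nabla\varphi\|_{L^1(\Sigma)}\qquad\text{for all }\varphi\in C^1_c(\Sigma).
\end{equation}
It implies that balls of radius $R$ centred on $\Sigma$ contain area at least $cR^n$. The classical proof uses the monotonicity formula, which is special to the area \cite{Allard}. De Philippis and Pigati \cite{DP} proved an anisotropic version for surfaces in $\R^3$ and integrands close to the area. We show that ellipticity alone is not enough.

\begin{theorem}\label{thm:geom}
Let $n\ge2$.
\begin{enumerate}
\item For some $m$, there are an elliptic integrand $G$ on $\R^m$, independent of $y$, and a properly embedded $G$-stationary cylinder $\Sigma\cong\R\times\Sp^{n-1}$ which is invariant under a translation and has compact quotient. Its area in $B_R$ is at most $CR$, and \eqref{eq:MS} fails on $\Sigma$ for every constant.
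\item There are a flat torus, an elliptic integrand $G$ on it, and a complete $G$-stationary immersion of $[0,\infty)\times\Sp^{n-1}$ which has finite area and dense image.
\end{enumerate}
\end{theorem}

We deduce Theorem \ref{thm:main} from (ii) by parametrizing the immersion conformally. The proof of (ii) has two parts.

First, we show that a large class of Hamiltonian systems can be realized as the evolution of the cross-section of a $G$-stationary tube, with the axial coordinate as time. The system prescribes the first derivatives of $G$ on the tangent planes of the tubes, and these data have no convexity at all. We add to the immersion many coordinates which carry no stress. They do not affect the equations, but they supply enough new minors to make $G$ convex.

Second, we need a time-periodic Hamiltonian with an orbit tending to zero. A thin tube oscillates quickly, so its actions tend to be adiabatic invariants, which prevents decay. We use two oscillators which are switched off in turn, and we change the shape of each one while it is at rest.

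Several of the ingredients have precedents. Building an integrand around a given map by convex extension is the method of \cite{SverakYan,MooneySavin}, and our extension lemma is a version with parameters of a theorem of Ghomi \cite{Ghomi}. Stationary points of polyconvex energies with high-dimensional targets are known to lack compactness, by an observation of \v Sver\'ak reported in \cite[\S1.1]{GT}. We pass from $G$ to $F$ through a dominance function, in the sense of Morrey \cite{Morrey} and Hildebrandt--von der Mosel \cite{HvdM}. Defeating adiabatic invariance by switching between families of orbits is reminiscent of the acceleration mechanism of Gelfreich and Turaev \cite{GelfreichTuraev}.

\subsection*{Outline and Notation}

Section \ref{sec:prelim} relates elliptic integrands to conformally invariant energies. In Section \ref{sec:main} we prove Theorems \ref{thm:main} and \ref{thm:geom}, assuming a realization theorem whose proof occupies Section \ref{sec:real}. Proposition \ref{prop:frame} is proved in Section \ref{sec:frame}.

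We write $\Sp\equiv\Sp^{n-1}$, $\T\equiv\R/4\Z$ and $\R^4_*\equiv\R^4\setminus\{0\}$. The round metric of $\Sp$ is $\mathrm d\omega^2$. Homogeneous always means positively homogeneous. We write $a\approx b$ if $a/b$ is bounded above and below by positive constants. A matrix $A$ is \emph{conformal} if $A^TA$ is a positive multiple of $\Id$. By the inequality of arithmetic and geometric means,
\begin{equation}\label{eq:AMGM}
|\wedge A|\le n^{-n/2}|A|^n,\quad\text{with equality if $A$ is conformal.}
\end{equation}

\section{Conformal invariance and parametric integrands}\label{sec:prelim}

Let $G$ be an elliptic integrand and let $X$ be a smooth immersion of an oriented Riemannian $n$-manifold. Given a positive orthonormal frame $\p_1,\dots,\p_n$, put $X_i=\p_iX$ and $\xi=X_1\wedge\dots\wedge X_n$. The integral $\int G(X,\xi)$ depends neither on the metric nor on the orientation. We regard $\Omega=G_\xi(X,\xi)$ as an $n$-covector and define the \emph{stresses}
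\[
\sigma^i\equiv\Omega(X_1,\dots,X_{i-1},\,\cdot\,,X_{i+1},\dots,X_n)\in(\R^m)^*.
\]
The first variation in the direction $\varphi$ is $\int\sum_i\sigma^i(\p_i\varphi)+G_y(X,\xi)\varphi$. Hence $X$ is $G$-stationary if and only if
\begin{equation}\label{eq:stat}
\ddiv\Big(\sum_i\sigma^i\otimes\p_i\Big)=G_y(X,\xi).
\end{equation}
By Euler's identity we always have
\begin{equation}\label{eq:euler}
\sigma^i(X_j)=G(X,\xi)\,\delta_{ij}.
\end{equation}

\begin{lemma}\label{lem:dom}
Let $G$ be an elliptic integrand on a flat torus. There is an integrand $F$ satisfying \eqref{eq:rep}--\eqref{eq:ell} such that $F(y,A)$ and $G(y,\wedge A)$ have the same value and the same first derivatives whenever $A$ is conformal. If $G$ does not depend on $y$, neither does $F$.
\end{lemma}

\begin{proof}
For small $\e>0$, the function $G_0=G-(1+\sqrt2)\e|\xi|$ is convex in $\xi$ and satisfies $G_0\geq2\e|\xi|$. Take $0\le\psi\in C_c^\infty((0,\e))$ with $\int\psi=1$, and set
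\[
f_0(y,s,\xi)\equiv\e s+\e\sqrt{s^2+|\xi|^2}+\int\max\{G_0(y,\xi),ts\}\,\psi(t)\dd t.
\]
The last term is $1$-homogeneous and convex in $(s,\xi)$, even in $\xi$, and nondecreasing in $s$. For $s>0$ it equals $s\Upsilon(G_0/s)$, where $\Upsilon$ is smooth, constant near $0$, and equal to the identity on $[\e,\infty)$. It is therefore smooth for $(s,\xi)\ne0$. Thus $f(y,s,\xi)\equiv f_0(y,n^{-n/2}s,\xi)$ satisfies \eqref{eq:rep}--\eqref{eq:ell}.

Put $s=n^{-n/2}|A|^n$ and $\xi=\wedge A$. Near a conformal matrix we have $G_0>\e s$, and so
\[
F(y,A)-G(y,\xi)=\e(s-|\xi|)+\e\big(\sqrt{s^2+|\xi|^2}-\sqrt2|\xi|\big).
\]
By \eqref{eq:AMGM}, the right-hand side is nonnegative and vanishes at conformal matrices. Its derivative therefore vanishes there too.
\end{proof}

\begin{corollary}\label{cor:dom}
Let $F,G$ be as in Lemma \ref{lem:dom}. If $u\in W^{1,n}(B)$ is a smooth, conformal, $G$-stationary immersion of $B\setminus\{0\}$, then $u$ is a stationary point of $\mathbb E$ in $B$.
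\end{corollary}

\begin{proof}
In $B\setminus\{0\}$ the columns of $F_A(u,\D u)$ are the stresses, and $F_y=G_y$. So \eqref{eq:euler} gives $T(u,\D u)=0$ a.e., which implies \eqref{eq:inner} in $B$, and \eqref{eq:stat} gives \eqref{eq:outer} in $B\setminus\{0\}$.

A point has zero $n$-capacity. Hence there are Lipschitz functions $0\le\eta_k\le1$ vanishing near $0$, with $\eta_k\to1$ a.e.\ and $\|\nabla\eta_k\|_{L^n}\to0$. Test \eqref{eq:outer} with $\eta_k\varphi$, where $\varphi\in C_c^\infty(B,\R^m)$. Since $F_A(u,\D u)\in L^{n/(n-1)}$ and $F_y(u,\D u)\in L^1$, we can let $k\to\infty$.
\end{proof}

\section{Theorems \ref{thm:main} and \ref{thm:geom}: Stationary tubes}\label{sec:main}

Besides the standard coordinates of $w\in\R^4_*$, we use the coordinates
\[
(q_0,r_0,q_1,r_1)\equiv|w|^{\frac n2-1}w.
\]
A \emph{Hamiltonian} is a smooth function $H\colon\T\times\R^4_*\to(0,\infty)$ which is $(n-1)$-homogeneous in $w$. Its \emph{orbits} are the solutions $w(\tau)$ of
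\begin{equation}\label{eq:ham}
\dot q_\alpha=\p_{r_\alpha}H,\qquad \dot r_\alpha=-\p_{q_\alpha}H,\qquad\alpha=0,1.
\end{equation}
The main step of the paper is the following result.

\begin{theorem}[Realization]\label{thm:real}
For every Hamiltonian $H$ there are $m\in\mathbb N$, a smooth map $Z\colon\R^4_*\times\Sp\to\R^{m-1}$ which is $1$-homogeneous in $w$, and an elliptic integrand $G$ on $\R\times\R^{m-1}$, with the following properties.
\begin{enumerate}
\item $G$ depends on $y$ only through its first coordinate modulo $4$. If $H$ does not depend on $\tau$, then $G$ does not depend on $y$.
\item For every orbit $w\colon I\to\R^4_*$, the map
\[
X(\tau,\omega)\equiv\big(\tau,Z(w(\tau),\omega)\big)
\]
is a $G$-stationary embedding of $I\times\Sp$.
\item The metric induced by $X$ is $a(\tau)^2\mathrm d\tau^2+b(\tau)^2\mathrm d\omega^2$, where $a\approx1$ and $b\approx|w|$.
\end{enumerate}
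\end{theorem}

We postpone the proof to Section \ref{sec:real} and first derive its consequences.

\subsection{A decaying orbit}

\begin{lemma}\label{lem:orbit}
There is a Hamiltonian with an orbit $w\colon[0,\infty)\to\R^4_*$ such that $|w(\tau)|\approx3^{-\tau/2}$.
\end{lemma}

\begin{proof}
Let $\mu=3^{n/2}$. Define quadratic forms $E_k$, $4$-periodic in $k\in\Z$, by
\[
E_\alpha\equiv\mu^{-1}q_\alpha^2+\mu r_\alpha^2,\qquad E_{\alpha+2}\equiv\mu q_\alpha^2+\mu^{-1}r_\alpha^2,\qquad\alpha=0,1.
\]
Let $\kappa\in C^\infty(\R)$ be positive in $(-1,1)$ and zero elsewhere, with $\frac{2(n-1)}n\int\kappa=\frac\pi2$. The function
\[
H^*(\tau,w)\equiv\sum_{k\in\Z}\kappa(\tau-k)\,E_k^{\frac{n-1}n}
\]
is $4$-periodic in $\tau$ and $(n-1)$-homogeneous in $w$. It is smooth and positive on the open cone $\mathcal O$ where neither $(q_0,r_0)$ nor $(q_1,r_1)$ vanishes.

For $H^*$, the equations \eqref{eq:ham} for the two pairs are uncoupled. Let $k\equiv\alpha\pmod 2$. On $[k-1,k+1]$ the pair $(q_\alpha,r_\alpha)$ is driven by the $k$-th term alone, so it stays on an ellipse $\{E_k=c_k\}$. The flow of $E_k$ runs along these ellipses with angular frequency $2$. During this time interval the pair therefore turns through the angle
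\[
\frac{2(n-1)}n\,c_k^{-1/n}\int\kappa=\frac\pi2\,c_k^{-1/n}.
\]
Suppose that $c_k=3^{-nl}$ for an integer $l\ge0$, and that at time $k-1$ the pair lies on the major axis of its ellipse. The angle $3^l\pi/2$ is an odd multiple of $\pi/2$. So at time $k+1$ the pair lies on the minor axis, at squared distance $c_k/\mu$ from the origin. This axis is the major axis for $E_{k+2}$, and
\[
c_{k+2}=c_k/\mu^2=3^{-n(l+1)}.
\]

Start the pair $(q_\alpha,r_\alpha)$ from $(\sqrt\mu,0)$ at time $\alpha-1$, so that $c_0=c_1=1$. By induction, $c_k=3^{-n\lfloor k/2\rfloor}$ for all $k\ge0$. Thus $q_\alpha^2+r_\alpha^2\approx3^{-n\tau/2}$ for $\tau\geq0$ and both values of $\alpha$. It follows that $|w|\approx3^{-\tau/2}$ and that $w/|w|$ stays in a compact subset of $\mathcal O$.

Let $0\le\vartheta\le1$ be a smooth $0$-homogeneous function on $\R^4_*$, supported in $\mathcal O$ and equal to $1$ near that compact set. Then $H=\vartheta H^*+(1-\vartheta)|w|^{n-1}$ is a Hamiltonian, and $w$ is one of its orbits.
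\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:geom}]
For (i), apply Theorem \ref{thm:real} to $H=|w|^{n-1}$. Each orbit is a uniform rotation, hence periodic, and $\Sigma=X(\R\times\Sp)$ is the required cylinder. Let $\varphi=\chi(\tau/R)$ for a fixed nonzero $\chi\in C_c^\infty(\R)$. As $R\to\infty$, the left-hand side of \eqref{eq:MS} grows like $R^{(n-1)/n}$, while the right-hand side stays bounded.

For (ii), apply Theorem \ref{thm:real} to the Hamiltonian and the orbit of Lemma \ref{lem:orbit}. The induced metric is complete because $a\approx1$. The area is a multiple of $\int_0^\infty ab^{n-1}\dd\tau$, which is finite.

Choose $\beta\in\R^{m-1}$ with $1,\beta_1,\dots,\beta_{m-1}$ rationally independent, and let $\Gamma$ be the lattice generated by $(4,\beta)$ and $\{0\}\times\Z^{m-1}$. Then $G$ descends to $\R^m/\Gamma$. Modulo $\Gamma$ we have $(\tau+4k,0)\equiv(\tau,-k\beta)$. By Kronecker's theorem, every point of the torus is therefore a limit point of $(\tau,0)$ as $\tau\to\infty$. Since $|X(\tau,\omega)-(\tau,0)|\le C|w(\tau)|\to0$, we conclude that
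\begin{equation}\label{eq:dense}
X\big((\tau_0,\infty)\times\Sp\big)\text{ is dense in }\R^m/\Gamma\text{ for every }\tau_0\geq0.\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $G$, $X$ and $\Gamma$ be as in the proof of Theorem \ref{thm:geom}(ii), and let $F$ be given by Lemma \ref{lem:dom}. Introduce the variable $t=\int_0^\tau a/b$. The induced metric becomes $b^2(\mathrm dt^2+\mathrm d\omega^2)$. Since $a\approx 1$ and $b\approx3^{-\tau/2}$, we have $1+t\approx3^{\tau/2}$ and $b\approx(1+t)^{-1}$. Define
\[
u(x)\equiv X\big(\tau(t),x/|x|\big),\qquad t=\log(1/|x|).
\]
This is a smooth $G$-stationary immersion of $B\setminus\{0\}$ with $\D u^T\D u=b^2|x|^{-2}\Id$, which gives (i). In particular $\D u\in L^n(B)$, and so $u\in W^{1,n}(B)$. By Corollary \ref{cor:dom}, $u$ is a stationary point of $\mathbb E$ in $B$. Finally, (ii) is \eqref{eq:dense}.
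\end{proof}

\begin{remark}[Compactness]
Let $n=2$ and let $U\colon\R^2\to\R^m$ be the conformal parametrization, as above, of the universal cover of the cylinder in Theorem \ref{thm:geom}(i). It is the sum of a linear map of rank one and a doubly periodic map. The maps $U(k\,\cdot)/k$ are smooth stationary points for a fixed integrand $F=F(A)$ satisfying \eqref{eq:rep}--\eqref{eq:ell}. They converge weakly to the linear map. The convergence is not strong, because their gradients are conformal. So the compactness theorem of \cite{GT} also fails in high codimension without frame indifference.
\end{remark}

\section{The realization theorem}\label{sec:real}

In this section we prove Theorem \ref{thm:real}. We first prescribe the value of $G$ and the stresses on the tangent planes of all the tubes. We then choose the remaining components of $G_\xi$ so that these data are strictly convex, and finally we extend them to a norm.

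\subsection{The stresses}

Let $V(\tau,w)$ be the vector field \eqref{eq:ham}, written in the standard coordinates of $w$. It is $0$-homogeneous. We have
\[
\tfrac12\sum_\alpha(r_\alpha\,\mathrm dq_\alpha-q_\alpha\,\mathrm dr_\alpha)=P(w)\cdot\mathrm dw,\qquad P(w)\equiv\tfrac12|w|^{n-2}(w_2,-w_1,w_4,-w_3).
\]
The exterior derivative of this form is $\sum_\alpha\mathrm dr_\alpha\wedge\mathrm dq_\alpha$. Hence, with $\dot P\equiv\D P(w)V$, the equations \eqref{eq:ham} say that
\begin{equation}\label{eq:ham2}
\p_wH\cdot v=(\D P\,v)\cdot V-\dot P\cdot v\qquad\text{for all }v\in\R^4.
\end{equation}
Differentiating $P\cdot w=0$ along $V$ gives $\dot P\cdot w=-P\cdot V$. Taking $v=w$ in \eqref{eq:ham2} gives $(n-1)H=nP\cdot V$. Thus
\begin{equation}\label{eq:g}
P\cdot V=-\dot P\cdot w=(n-1)g,\qquad\text{where } g\equiv H/n=H-P\cdot V>0.
\end{equation}

We do not fix the target yet, but describe it through its linear functions. Let $\V$ be the space of smooth functions on $\R^4_*\times\Sp$ which are $1$-homogeneous in $w$. Restriction identifies $\V$ with $C^\infty(M)$, where $M\equiv\Sp^3\times\Sp$. For $d\ge2$, let $\V_d\subset\V$ consist of the functions which agree on $M$ with a polynomial in $(w,\omega)$ of degree at most $d$. Put
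\[
\W\equiv\R y^0\oplus\V,\qquad \W_d\equiv\R y^0\oplus\V_d,
\]
where $y^0$ is a symbol which stands for the axial coordinate. Once $d$ has been chosen, we let $Z=(Z^1,\dots,Z^{m-1})$ be an $L^2(M)$-orthonormal basis of $\V_d$. We then identify $\W_d$ with $(\R^m)^*$, so that $y^0,Z^1,\dots,Z^{m-1}$ are the coordinate functions.

Fix $\tau$, a point $p=(w,\omega)$, and a positive orthonormal basis $e_2,\dots,e_n$ of $T_\omega\Sp$. Define linear functionals on $\W$ by
\[
X_1(cy^0+\phi)\equiv c+\p_w\phi(p)\cdot V(\tau,w),\qquad X_i(cy^0+\phi)\equiv\p_{e_i}\phi(p)\quad(i\geq2).
\]
Their restrictions to $\W_d$ are vectors of $\R^m$. Along an orbit, these vectors are the derivatives of the map $X$ of Theorem \ref{thm:real} in the frame $\p_\tau,e_2,\dots,e_n$.

For $v\in\R^4$ and $e\in\R^n$, let $[v,e]\in\V_2$ be the function $(\tilde w,\tilde\omega)\mapsto(v\cdot\tilde w)(e\cdot\tilde\omega)$. Then
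\begin{equation}\label{eq:bracket}
X_1[v,e]=(v\cdot V)(e\cdot\omega),\qquad X_i[v,e]=(v\cdot w)(e\cdot e_i)\quad(i\ge2).
\end{equation}
The stresses we prescribe are the following elements of $\W_2$:
\[
\sigma^1\equiv Hy^0-[P,\omega],\qquad\sigma^i\equiv-\tfrac1{n-1}[\dot P,e_i]\quad(i\ge2).
\]

\begin{lemma}\label{lem:stress}
The following identities hold.
\begin{enumerate}
\item $X_j(\sigma^i)=g\,\delta_{ij}$.
\item Let $(\tau,w,\omega,e_2,\dots,e_n)$ move along any smooth curve, and denote by a prime the derivative along it. Then $\sum_iX_i'(\sigma^i)=g'-H_\tau\tau'$.
\item If $w=w(\tau)$ is an orbit, then on $I\times\Sp$ with the product metric we have
\[
\ddiv\Big(\sigma^1\otimes\p_\tau+\sum_{i\geq2}\sigma^i\otimes e_i\Big)=H_\tau\,y^0.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{eq:g}, \eqref{eq:bracket} and $\omega\cdot e_i=0$.

For (ii), we differentiate \eqref{eq:bracket} with $v,e$ fixed and use $\omega\cdot\omega'=e_i\cdot e_i'=0$. This gives
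\[
\sum_iX_i'(\sigma^i)=-P\cdot V'-\dot P\cdot w'.
\]
On the other hand, $g=H-P\cdot V$ and \eqref{eq:ham2} give
\[
g'=H_\tau\tau'+\p_wH\cdot w'-(\D P\,w')\cdot V-P\cdot V'=H_\tau\tau'-\dot P\cdot w'-P\cdot V'.
\]

For (iii), note that $\p_wH\cdot V=0$. Along an orbit we therefore have $\frac{\mathrm d}{\mathrm d\tau}\sigma^1=H_\tau y^0-[\dot P,\omega]$. The divergence of the spherical part is $-\frac1{n-1}[\dot P,\Delta_\Sp\omega]=[\dot P,\omega]$.
\end{proof}

\subsection{Exposing forms}

An element $\Omega\in\Lambda^n\W$ is a finite sum of products $\alpha_1\wedge\dots\wedge\alpha_n$ with $\alpha_i\in\W$. Such a product acts on $n$ functionals $Y_j$ by $\det(Y_j\alpha_i)$. We define
\[
h_\Omega(\tau,p)\equiv\frac{\Omega(X_1,\dots,X_n)}{g}.
\]
This does not depend on the basis $(e_i)$, and it is $0$-homogeneous in $w$. It is thus a smooth function on $\T\times M$.

Fix $(\tau,p)$. Let $\mathcal S$ be the span of the $\sigma^i$ and let $\mathcal A=\bigcap_i\ker X_i$. By Lemma \ref{lem:stress}(i) we have $\W=\mathcal S\oplus\mathcal A$, and the projection onto $\mathcal S$ is $\alpha\mapsto g^{-1}\sum_iX_i(\alpha)\sigma^i$. Consequently
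\begin{equation}\label{eq:split}
\Lambda^n\W=\Lambda^n\mathcal S\oplus(\Lambda^{n-1}\mathcal S\wedge\mathcal A)\oplus\mathcal I,
\end{equation}
where $\mathcal I$ is spanned by the products with at least two factors in $\mathcal A$. Put
\[
\Omega_0\equiv g^{1-n}\sigma^1\wedge\dots\wedge\sigma^n.
\]
The form $\Omega_0$ and the spaces in \eqref{eq:split} do not change if we rescale $w$ or change the basis $(e_i)$.

We call $\Omega$ \emph{compatible} at $(\tau,p)$ if $\Omega\in\Omega_0+\mathcal I$. In that case
\begin{equation}\label{eq:compat}
\Omega(X_1,\dots,X_{i-1},Y,X_{i+1},\dots,X_n)=Y(\sigma^i)\qquad\text{for every functional }Y.
\end{equation}
Indeed, this holds for $\Omega_0$ by Lemma \ref{lem:stress}(i), and elements of $\mathcal I$ do not contribute to the left-hand side. By \eqref{eq:compat} and Lemma \ref{lem:stress}(i)--(ii), a compatible form satisfies
\begin{equation}\label{eq:crit}
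h_\Omega(\tau,p)=1,\qquad p\text{ is a critical point of }h_\Omega(\tau,\cdot).
\end{equation}

\begin{definition}
A form $\Omega$ is \emph{exposing} at $(\tau,p)$ if it is compatible there, the Hessian of $h_\Omega(\tau,\cdot)$ at $p$ is negative definite, and $|h_\Omega(\tau,\cdot)|<1$ on $M\setminus\{p\}$.
\end{definition}

\begin{lemma}\label{lem:expose}
At each point of $\T\times M$ there is an exposing form in $\Lambda^n\W$.
\end{lemma}

\begin{proof}
Fix the point $(\tau,p)$. By homogeneity we may replace $M$ with $L\times\Sp$, where $L=\{w:g(\tau,w)=1\}$. Every smooth function on $L\times\Sp$ extends uniquely to an element of $\V$. The field $V$ is tangent to $L$, and by \eqref{eq:g} it does not vanish.

Write $p=(w_*,\omega_*)$. Choose coordinates $(x_1,s_1,s_2)$ on $L$, centred at $w_*$, in which $V=\p_{x_1}$. Choose coordinates $(x_2,\dots,x_n)$ on $\Sp$, centred at $\omega_*$, with $\p_{x_i}=e_i$ at $\omega_*$. In the chart $z=(x,s)$ we have
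\[
h_{\alpha_1\wedge\dots\wedge\alpha_n}=J\det(\p_{x_j}\alpha_i),
\]
where $y^0$ is read as $x_1$, and $J$ is a smooth positive function with $J(0)=1$. Fix a smooth function $0\le\chi\le1$ supported in $\{|z|<1\}$ and equal to $1$ on $\{|z|\le\frac12\}$. For small $\rho>0$ put $\chi_\rho=\chi(\cdot/\rho)$ and $\hat x_i=\chi_\rho x_i$.

\medskip
\textbf{Step 1:} \textit{localization.} At $p$ we have $X_j(\hat x_i)=\delta_{ij}=X_j(\sigma^i)$, so $\sigma^i-\hat x_i\in\mathcal A$. Write $\sigma^i=\hat x_i+(\sigma^i-\hat x_i)$ in $\Omega_0$, expand, and discard the terms which lie in $\mathcal I$. We obtain the compatible form
\[
\Omega_1\equiv\hat x_1\wedge\dots\wedge\hat x_n+\sum_{i=1}^n\hat x_1\wedge\dots\wedge(\sigma^i-\hat x_i)\wedge\dots\wedge\hat x_n,
\]
where $\sigma^i-\hat x_i$ occupies the $i$-th place. Since $n\geq2$, each term has a factor $\hat x_j$. Hence $h_{\Omega_1}$ is supported in $\{|z|<\rho\}$, and it is bounded independently of $\rho$. On $\{|z|\le\rho/2\}$ it agrees with a smooth function which does not depend on $\rho$. By \eqref{eq:crit}, this function is $1+O(|z|^2)$.

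\medskip
\textbf{Step 2:} \textit{the Hessian.} We modify the product $\hat x_1\wedge\dots\wedge\hat x_n$ in $n+2$ ways. For each $i$, we choose some $j\ne i$ and replace $\hat x_i,\hat x_j$ with $\frac12x_i\hat x_i,\,x_i\hat x_j$. For $l=1,2$, we replace $\hat x_1,\hat x_2$ with $s_l\hat x_1,\,s_l\hat x_2$. Let $\Omega_2$ be the sum of the resulting products. The new factors vanish to second order at $p$, so $\Omega_2\in\mathcal I$. On $\{|z|\le\rho/2\}$ the corresponding determinants are $x_i^2$ and $s_l^2$, so $h_{\Omega_2}=J|z|^2$ there.

Fix a large constant $K$, independent of $\rho$, and let $h=h_{\Omega_1-K\Omega_2}$. For all small $\rho$,
\begin{equation}\label{eq:h}
0<h\le1-|z|^2\ \text{ on }\{|z|\le\rho/2\},\qquad\operatorname{supp}h\subset\{|z|<\rho\},\qquad|h|\le C,
\end{equation}
with $C$ independent of $\rho$.

\medskip
\textbf{Step 3:} \textit{corrections away from $p$.} We claim that if $k\in C^\infty(L\times\Sp)$ vanishes near $p$ and $\int_\Sp k(w,\cdot)=0$ for all $w\in L$, then $k=h_{\Omega_3}$ for some $\Omega_3\in\mathcal I$.

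By Hodge theory, $k\operatorname{vol}_\Sp=\mathrm d_\Sp\beta$ for an $(n-2)$-form $\beta$ on $\Sp$ which depends smoothly on $w$. Near $p$ we have $\mathrm d_\Sp\beta=0$. If $n=2$, we subtract $\beta(w,\omega_*)$ from $\beta$. If $n\geq3$, the Poincar\'e lemma gives $\beta=\mathrm d_\Sp\gamma$ near $p$, with $\gamma$ smooth in $w$, and we subtract $\mathrm d_\Sp$ of a cut-off of $\gamma$. In both cases we may therefore assume that $\beta=0$ on $\{|z|\le\rho'\}$, for some $\rho'>0$.

In terms of the coordinates $\omega_1,\dots,\omega_n$ of $\R^n\supset\Sp$, write
\[
\beta=\sum_I\beta_I\,\mathrm d\omega_{I_1}\wedge\dots\wedge\mathrm d\omega_{I_{n-2}},
\]
with smooth functions $\beta_I$ on $L\times\Sp$ which vanish on $\{|z|\le\rho'\}$. Define
\[
\Omega_3\equiv\sum_I(y^0-\chi_{\rho'}x_1)\wedge\beta_I\wedge\omega_{I_1}\wedge\dots\wedge\omega_{I_{n-2}}\in\Lambda^n\W.
\]
The first two factors lie in $\mathcal A$, so $\Omega_3\in\mathcal I$. The term $\chi_{\rho'}x_1$ does not contribute to $h_{\Omega_3}$, since $\beta_I$ vanishes near its support. Moreover $X_1y^0=1$ and $X_iy^0=0$ for $i\geq2$. Hence $h_{\Omega_3}\operatorname{vol}_\Sp=\mathrm d_\Sp\beta$, which proves the claim.

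\medskip
\textbf{Step 4:} \textit{conclusion.} Fix $\psi\in C^\infty(\Sp)$ which vanishes near $\omega_*$ and has integral $1$. Put
\[
\bar h(w)\equiv\int_\Sp(1-\chi_{\rho/2})h\dd\omega,\qquad k\equiv\bar h(w)\psi(\omega)-(1-\chi_{\rho/2})h.
\]
Step 3 applies to $k$. The form $\Omega=\Omega_1-K\Omega_2+\Omega_3$ is compatible, and
\[
h_\Omega=\chi_{\rho/2}\,h+\bar h\,\psi.
\]
For small $\rho$ the two terms have disjoint supports, and $|\bar h|\le C\rho^{n-1}$ by \eqref{eq:h}. Together with the first bound in \eqref{eq:h}, this shows that $\Omega$ is exposing.
\end{proof}

\begin{proposition}\label{prop:finite}
There are $d\geq2$ and a smooth map $\T\times M\to\Lambda^n\W_d$, $(\tau,p)\mapsto\Omega_{\tau,p}$, such that $\Omega_{\tau,p}$ is exposing at $(\tau,p)$.
\end{proposition}

\begin{proof}
Let $\Pi_{\tau,p}$ be the projection onto $\mathcal I$ in \eqref{eq:split}. It is computed by splitting each factor along $\mathcal S\oplus\mathcal A$ and keeping the terms with at least two factors in $\mathcal A$. Since $\mathcal S\subset\W_2$, it preserves $\Lambda^n\W_d$, and there it depends smoothly on $(\tau,p)$.

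Fix $(\tau_*,p_*)$ and an exposing form $\Omega$ at this point, written as a finite sum of products. Polynomials are dense in $C^3(M)$, so we can approximate all the factors in $C^3$ by elements of some $\W_d$. Let $\tilde\Omega\in\Lambda^n\W_d$ be the resulting form, and consider
\[
\tilde\Omega_{\tau,p}\equiv\Omega_0(\tau,p)+\Pi_{\tau,p}\tilde\Omega,
\]
which is compatible at $(\tau,p)$. We have $\Omega=\Omega_0(\tau_*,p_*)+\Pi_{\tau_*,p_*}\Omega$. So if the approximation is good and $(\tau,p)$ is near $(\tau_*,p_*)$, then $h_{\tilde\Omega_{\tau,p}}(\tau,\cdot)$ is close to $h_\Omega(\tau_*,\cdot)$ in $C^2(M)$. In particular, in a chart around $p_*$ it has negative definite Hessian and is positive on a fixed ball, and it has modulus less than $1$ outside that ball. By \eqref{eq:crit} it has a critical point at $p$, with value $1$. Hence $\tilde\Omega_{\tau,p}$ is exposing at $(\tau,p)$.

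Finitely many such neighbourhoods cover $\T\times M$, and we take the largest of the corresponding degrees $d$. The exposing forms at a given point form a convex set, so we can glue the local families with a partition of unity.
\end{proof}

\subsection{Extension to a norm}

\begin{lemma}\label{lem:ext}
Let $E$ be a Euclidean space, and let $\xi\colon\T\times M\to E$ and $\Omega\colon\T\times M\to E^*$ be smooth. Suppose that for every $(\tau,p)$ the function $\tilde p\mapsto\Omega_{\tau,p}(\xi_{\tau,\tilde p})$ has a nondegenerate maximum at $p$, with value $1$, and has modulus less than $1$ elsewhere. Then there is a smooth family $G(\tau,\cdot)$, $\tau\in\T$, of uniformly convex norms on $E$ such that
\[
G(\tau,\xi_{\tau,p})=1,\qquad G_\xi(\tau,\xi_{\tau,p})=\Omega_{\tau,p}.
\]
\end{lemma}

\begin{proof}
We omit $\tau$ from the notation. All constants are uniform in $\tau$, by compactness.

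Differentiating the identity $\Omega_p(\mathrm d\xi_p)=0$ shows that the Hessian in the hypothesis is $v\mapsto-\mathrm d\Omega_p(v)\big(\mathrm d\xi_p(v)\big)$. Hence $\xi$ is an immersion. The hypothesis also shows that $\xi$ is injective and that $\xi(M)$ is disjoint from $-\xi(M)$. So $K=\xi(M)\cup(-\xi(M))$ is a compact submanifold of $E$, which depends smoothly on $\tau$. For $z=\pm\xi_p$ set $\Omega_z=\pm\Omega_p$. There is $c>0$ such that
\begin{equation}\label{eq:quad}
\Omega_z(z)=1,\qquad\Omega_z(x)\le1-c|x-z|^2\qquad\text{for all }x,z\in K.
\end{equation}

Let $\pr$ be the nearest point projection onto $K$. Near $K$ define
\[
\Phi(x)\equiv\Omega_{\pr x}(x)+\Lambda\dist(x,K)^2.
\]
The covector $\Omega_z$ annihilates $T_zK$. Differentiating $\Omega_z(z)=1$ along $K$ thus gives $\mathrm d\Omega_z(v)(z)=0$ for $v\in T_zK$. It follows that $\Phi=1$ and $\D\Phi(z)=\Omega_z$ on $K$. If $\gamma$ is a curve in $K$ with $\gamma(0)=z$, then by \eqref{eq:quad}
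\[
\D^2\Phi(z)[\dot\gamma,\dot\gamma]=-\Omega_z(\ddot\gamma)\ge2c|\dot\gamma|^2.
\]
On $K$, the Hessian of $\dist(\cdot,K)^2$ is twice the normal projection. So we can fix $\Lambda$ such that $\D^2\Phi>0$ on $K$.

Next consider the convex function on $E$
\[
\Psi(x)\equiv\max\big\{\Omega_z(x)+v\cdot(x-z):\ z\in K,\ v\perp T_zK,\ |v|\le\delta\big\}.
\]
For $x,z\in K$ and $v\perp T_zK$ we have $|v\cdot(x-z)|\le C|v||x-z|^2$. By \eqref{eq:quad}, we can therefore fix $\delta>0$ such that $\Psi=1$ on $K$. Taking $z=\pr x$ shows that, near $K$,
\[
\Psi-\Phi\geq\delta\dist(\cdot,K)-\Lambda\dist(\cdot,K)^2.
\]
Choose $r\le\delta/(4\Lambda)$ so small that $\Phi$ is smooth, with $\D^2\Phi>0$, on $U=\{\dist(\cdot,K)\le2r\}$. Put $\e=\delta r/8$. Then $\Psi\geq\Phi+4\e$ where $r\le\dist(\cdot,K)\le2r$.

Both $\Phi$ and $\Psi$ are even, and $\Psi$ is continuous in $(\tau,x)$. Mollify $\Psi-2\e$ in $(\tau,x)$ with a kernel which is even in $x$, and add a small positive multiple of $|x|^2$. This gives a smooth function $\tilde\Psi$, even and strongly convex in $x$, with $|\tilde\Psi-\Psi+2\e|<\e$ on $U$. Thus
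\[
\tilde\Psi<\Phi-\e\ \text{ on }K,\qquad\tilde\Psi>\Phi+\e\ \text{ where }r\le\dist(\cdot,K)\le2r.
\]
Let $\varrho$ be a smooth, even, convex function with $\varrho(t)=|t|$ for $|t|\geq\e$. Define
\[
\Theta\equiv\tfrac12\big(\Phi+\tilde\Psi+\varrho(\Phi-\tilde\Psi)\big)\ \text{ on }U,\qquad\Theta\equiv\tilde\Psi\ \text{ outside }U.
\]
Then $\Theta$ is smooth in $(\tau,x)$, even and coercive in $x$, and equal to $\Phi$ near $K$. Since $|\varrho'|\le1$ and $\varrho''\geq0$, we have $\D^2\Theta>0$ everywhere. By strict convexity and evenness, $\Theta(0)<1$.

So $\{\Theta\le1\}$ is a symmetric convex body with smooth, positively curved boundary. We let $G$ be its gauge, which is smooth in $\tau$ by the implicit function theorem. For $z\in K$ we have $G(z)=1$, and $G_\xi(z)$ is a multiple of $\D\Theta(z)=\Omega_z$. Both covectors take the value $1$ at $z$, so they coincide.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm:real}}

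Fix $d$ and $\Omega_{\tau,p}$ as in Proposition \ref{prop:finite}. This determines $m$ and $Z$. Apply Lemma \ref{lem:ext} with $E=\Lambda^n\R^m$ and $\xi_{\tau,p}=g^{-1}X_1\wedge\dots\wedge X_n$. By homogeneity, for all $\tau\in\T$ and $p\in\R^4_*\times\Sp$ we obtain
\begin{equation}\label{eq:jet}
G(\tau,X_1\wedge\dots\wedge X_n)=g,\qquad G_\xi(\tau,X_1\wedge\dots\wedge X_n)=\Omega_{\tau,p}.
\end{equation}
We view $G$ as an elliptic integrand on $\R^m$, with $\tau=y^0$. If $H$ does not depend on $\tau$, then neither do $X_i$, $\sigma^i$ and $g$, and we use $G(0,\cdot)$ and $\Omega_{0,p}$ for all $\tau$. This proves (i).

By \eqref{eq:compat}, the stresses of $G$ on the frame $X_1,\dots,X_n$ are the prescribed $\sigma^i$. Differentiate the first identity of \eqref{eq:jet} in $\tau$, keeping $p$ fixed. This gives $G_\tau+\sum_iX_i'(\sigma^i)=g'$. By Lemma \ref{lem:stress}(ii), we conclude that
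\[
G_\tau(\tau,X_1\wedge\dots\wedge X_n)=H_\tau.
\]
Along an orbit, Lemma \ref{lem:stress}(iii) is then exactly \eqref{eq:stat}, so $X$ is $G$-stationary. It is an immersion by Lemma \ref{lem:stress}(i). It is an embedding because $\tau$ and the entries of $w(\tau)\otimes\omega$ are linear functions of $X$. This proves (ii).

The group $\mathrm O(n)$ acts on $\V_d$, through the variable $\omega$, by isometries of $L^2(M)$. Hence $Z(w,R\omega)$ is obtained from $Z(w,\omega)$ by an orthogonal matrix which depends only on $R\in\mathrm O(n)$. The induced metric is therefore $\mathrm O(n)$-invariant, and so it has the form $a(\tau)^2\mathrm d\tau^2+b(\tau)^2\mathrm d\omega^2$. Here $a=|X_1|$ and $b=|X_2|$ are positive continuous functions of $(\tau,w)\in\T\times\R^4_*$, homogeneous in $w$ of degrees $0$ and $1$. This proves (iii).\qed

\section{Proposition \ref{prop:frame}: Frame indifferent integrands}\label{sec:frame}

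We use the following theorem of Sharp and Topping \cite[Theorem 1.1]{SharpTopping}, which builds on \cite{Riviere}. Let $v\in W^{1,2}$ solve $\Delta v=\sum_i\Xi_i\p_iv+k$ in a disc, where the matrices $\Xi_i\in L^2$ are antisymmetric and $k\in L^p$ with $1<p<2$. Then $v\in W^{2,p}_{\rm loc}$.

\begin{proof}[Proof of Proposition \ref{prop:frame}]
Let $d=|\wedge A|=(\det A^TA)^{1/2}$. As in \cite[\S2 and Lemma 5.1]{GT}, one computes
\[
F_A(A)=A\,S(A^TA),\qquad S\equiv2f_s\,\Id+\frac{f_d}{d}\cof(A^TA),\qquad T(A)=f_s\,\big(|A|^2\Id-2A^TA\big).
\]
Since $f$ is even in $d$, the matrix $S$ is a smooth $0$-homogeneous function of $A^TA\neq0$. Moreover $S(\Id)=c\,\Id$, where $c=f(2,1)\geq f(2,0)>0$. As $f_s\geq\nu$ and $|T(A)|\le C|A|^2$, it follows that
\[
|F_A(A)-cA|\le C\,\frac{|T(A)|}{|A|}\le C|T(A)|^{1/2}.
\]
The field $T(\D u)$ is symmetric, traceless and divergence free. Its entries are therefore harmonic, hence locally bounded. So $Y\equiv F_A(\D u)-c\,\D u$ is locally bounded.

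Let $Q(x)$ be the orthogonal projection onto $T_{u(x)}\mathcal N$. The columns of $F_A(\D u)$ are tangent to $\mathcal N$, so the Euler--Lagrange system reads $\ddiv F_A(\D u)=\sum_i\p_iQ\,F_A(\D u)e_i$. The matrices $\Xi_i=\p_iQ\,Q-Q\,\p_iQ$ are antisymmetric and belong to $L^2$. Since $Q\,\p_iQ\,Q=0$, we have $\p_iQ\,\p_iu=\Xi_i\p_iu$. Thus
\[
c\,\Delta u+\ddiv Y=c\sum_i\Xi_i\p_iu+\sum_i\p_iQ\,Ye_i.
\]
In a disc compactly contained in $B$, solve $c\,\Delta\phi=\ddiv Y$ with $\phi\in W^{1,q}$ for all $q<\infty$. Then $v=u+\phi$ satisfies
\[
\Delta v=\sum_i\Xi_i\p_iv+k,\qquad k=\sum_i\big(c^{-1}\p_iQ\,Ye_i-\Xi_i\p_i\phi\big),
\]
and $k\in L^p$ for all $p<2$. Hence $v\in W^{2,p}_{\rm loc}$ for all $p<2$, and $u=v-\phi\in W^{1,q}_{\rm loc}$ for all $q<\infty$.
\end{proof}

\end{document}
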